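# Counting nilpotent extensions: Malle's conjecture and its twisted form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alberts determined the growth rate of the number of solutions of bounded discriminant to an embedding problem with abelian kernel. We treat nilpotent kernels of arbitrary class. We prove the conjectured upper bound, with the exact power of the logarithm, in all cases. We prove the conjectured asymptotic under a hypothesis on roots of unity that is vacuous for abelian kernels. In particular, the strong form of Malle's conjecture holds over $\mathbb Q$ for every nilpotent transitive group of odd order.

## 1. Introduction

Let $K$ be a number field with absolute Galois group $\Gamma$ and cyclotomic character $\chi$. Let $G$ be a finite permutation group, $1\ne T\trianglelefteq G$, and $\pi:\Gamma\to G$ a surjection. Let $L$ be the fixed field of $\pi^{-1}(T)$.

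A *lift* is a homomorphism $\phi:\Gamma\to G$ with $\phi\equiv\pi \bmod T$. Lifts correspond to crossed homomorphisms in $Z^1(K,T(\pi))$. Let $D(\phi)=\prod_vD_v(\phi_v)$ be the norm of the discriminant of the associated étale algebra, and put
$$\mathcal N(X)=\#\{\text{surjective lifts }\phi: D(\phi)\le X\}.$$
Let $\operatorname{ind}g$ be the degree of $G$ minus the number of cycles of $g$. Put
$$a=\min_{1\ne g\in T}\operatorname{ind}g,\qquad C=\{g\in T:\operatorname{ind}g=a\},\qquad M=\langle C\rangle .$$
Let $b$ be the number of orbits of $\Gamma$ on the $T$-conjugacy classes in $C$, under $\gamma*g=\pi(\gamma)g^{1/\chi(\gamma)}\pi(\gamma)^{-1}$. The Malle–Bhargava prediction of Alberts [A] is $\mathcal N(X)\sim cX^{1/a}(\log X)^{b-1}$. For $T=G$ transitive, this is Malle's conjecture.

### Previous results

For abelian $T$, Alberts [A] proved the predicted order of magnitude. Alberts–O'Dorney [AO] proved the asymptotic, and Alberts [A2] obtained power savings.

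For nilpotent $T=G$, the main known results are these.

- Klüners–Malle [KM] proved $X^{1/a}\ll\mathcal N(X)\ll X^{1/a+\varepsilon}$ in the regular representation.
- Klüners [Kl] gave upper bounds in every representation, with a power of $\log X$ that in general exceeds $b-1$.
- In the regular representation, Koymans–Pagano [KP] proved the asymptotic when $M$ is central and the sharp upper bound when $M$ is abelian.
- Alberts–Lemke Oliver–Wang–Wood [ALWW] proved an asymptotic whenever $M$ is abelian.
- Shankar–Varma [SV] treated $D_4$ in degree 8, where $M$ is nonabelian.
- Alberts–Bucur [AB] obtained asymptotics for further groups with nonabelian $M$, including a list of 2-groups and groups built from them. Assuming a Lindelöf-type hypothesis, they treat the case where $C$ lies in a union of abelian normal subgroups, also in the twisted setting. Their method does not determine the power of $\log X$.

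### New results

**Theorem 1.** *Let $T$ be nilpotent.*

**(A)** *We have $\mathcal N(X)\ll X^{1/a}(\log X)^{b-1}$.*

**(B)** *Suppose that*
$$\mu_p\not\subset L\quad\text{for every prime }p\text{ dividing }|[M,M]|.\tag{H}$$
*Then $\mathcal N(X)\sim cX^{1/a}(\log X)^{b-1}$ with $c>0$.*

**(C)** *If $M=T$ and $\mu_p\not\subset L$ for all $p$ dividing $|T|$, then*
$$c=\frac{|T|}{a^{b-1}(b-1)!}\lim_{s\to1^+}(s-1)^b\prod_v\frac1{|T|}\sum_{\phi_v}D_v(\phi_v)^{-s/a},$$
*where $v$ runs over all places and $\phi_v$ over local lifts.*

**Corollary 2.** *Let $G\neq1$ be a nilpotent transitive group and $K$ any number field. The number $N(K,G;X)$ of $G$-extensions with discriminant of norm at most $X$ satisfies*
$$X^{1/a(G)}(\log X)^{-O(1)}\ll N(K,G;X)\ll X^{1/a(G)}(\log X)^{b(K,G)-1}.$$
*If $|[M,M]|$ is prime to the number of roots of unity in $K$, then the strong form of Malle's conjecture holds for $G$ over $K$. This includes every nilpotent $G$ of odd order over $\mathbb Q$.*

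For example, for odd $p$ the number of Galois extensions of $\mathbb Q$ whose group is the Heisenberg group of order $p^3$ is asymptotic to $cX^{1/(p^3-p^2)}(\log X)^{p+1}$.

All results are unconditional. When (H) fails, as it does for 2-groups with nonabelian $M$, we do not prove an asymptotic.

### Method

We descend the lower central series by Poisson summation, used as in [AO]. The nonzero frequencies are higher analogues of Rédei symbols. We difference them in several primes, identify the result with a Frobenius symbol, and save an arbitrary power of $\log X$.

Differencing to obtain governing fields is Smith's idea [Sm]. A trilinear estimate for Rédei symbols appears in Koymans–Smith [KS]. Our parametrization by inertia generators is in the spirit of Koch's presentations and of [KP].

## 2. Preliminaries

Put $m=|T|$ and $E=L(\mu_m)$, and view $\chi$ modulo $m$. Let $S$ consist of the places that are archimedean, divide $|G|$, or ramify in $E$.

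Identify $\mu_m$ with $\frac1m\mathbb Z/\mathbb Z$ as a group. Write $V^*=\operatorname{Hom}(V,\mu_m)$, $e(x)=e^{2\pi ix}$, $[x,y]=xyx^{-1}y^{-1}$ and $[d]=\{1,\dots,d\}$. An ideal $\mathfrak n$ has norm $|\mathfrak n|$ and $\#\mathfrak n$ prime factors.

Fix a small $\varepsilon>0$ and a large $B$, and put $\mathcal L=\log X$ and $Y=\exp(\mathcal L^\varepsilon)$. Implied constants may depend on $K,G,\pi,\varepsilon,B$. Those in exponents and bases, as in $\mathcal L^{O(1)}$ or $O(1)^{\#\mathfrak n}$, are independent of $\varepsilon$ and $B$.

### 2.1 Local invariants

Fix decomposition groups $\Gamma_v$. For $q\notin S$ and $k=|q|$, the tame quotient of $\Gamma_q$ has generators $\sigma=\sigma_q$, $\tau=\tau_q$ and the single relation $\sigma\tau\sigma^{-1}=\tau^k$.

In the extension defined by a normalized 2-cocycle $o$ with values in $\mu_m$, this relation fails by
$$o(\sigma,\tau)-o(\tau^k,\sigma)-\sum_{j<k}o(\tau^j,\tau).$$
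This gives an isomorphism $H^2(K_q,\mu_m)\to\mu_m$, which equals $\operatorname{inv}_q$ up to a unit. We choose the generator $\tau_q$ so that it equals $k\operatorname{inv}_q$.

Let $V$ be a tame module killed by $m$, and let $\eta\in Z^1(K_q,V^*)$ and $z\in Z^1(K_q,V)$. If $\eta(\tau)$ kills $z(\tau)$ and $(\tau-1)V$, we obtain
$$\operatorname{inv}_q(\eta\cup z)=k^{-1}\eta(\sigma)(\sigma z(\tau))-\eta(\tau)(z(\sigma)).\tag{1}$$

### 2.2 A presentation

Call a profinite group *$m$-nilpotent* if it is a product of pro-$p$ groups with $p\mid m$. Let $\Omega$ be the maximal $m$-nilpotent extension of $E$. Put $\mathcal G=\operatorname{Gal}(\Omega/K)$ and $\mathcal P=\operatorname{Gal}(\Omega/E)$. Every lift factors through $\mathcal G$.

By class field theory and the Frattini argument, $\mathcal G$ is generated by the $\tau_q$ for $q\notin S$ and finitely many further elements. Let $F$ be the free profinite group on these generators, converging to 1. Let $F_E$ be the preimage of $\mathcal P$. Lift each $\sigma_q$ to $F$ and put $\rho_q=\sigma_q\tau_q\sigma_q^{-1}\tau_q^{-|q|}$.

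A *formal homomorphism* is a continuous homomorphism from $F$ to a finite group under which $F_E$ has $m$-nilpotent image. It is *genuine* if it factors through $\mathcal G$.

**Lemma 3.** *There is a finite set $W_0\subset F$ such that a formal homomorphism is genuine if and only if it kills $W_0$ and every $\rho_q$.*

*Proof.* Let $\mathcal G'$ be the largest quotient of $F$ in which the $\rho_q$ die and the image $\mathcal P'$ of $F_E$ is $m$-nilpotent. Let $R=\ker(\mathcal P'\to\mathcal P)$. It suffices to show that $H^1(R,\mathbb F_p)^{\mathcal P'}$ is finite for $p\mid m$, since then $R$ is finitely generated as a normal subgroup. By the five-term sequence, we need
$$\ker\big(H^2(\mathcal P,\mathbb F_p)\to H^2(\mathcal P',\mathbb F_p)\big)\quad\text{and}\quad H^1(\mathcal P',\mathbb F_p)/H^1(\mathcal P,\mathbb F_p)$$
to be finite.

For each place $w$ of $E$ not above $S$, the local map $\Gamma_w\to\mathcal P$ lifts to $\mathcal P'$. Also $H^2(\mathcal P,\mathbb F_p)$ embeds in $\operatorname{Br}(E)[p]$. So the first group consists of Brauer classes that are trivial outside $S$, and is finite.

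A character of $\mathcal P'$ kills almost all the lifted inertia groups $I_w$. By Kummer theory, the image of $H^1(E,\mathbb F_p)$ in $\bigoplus_w\operatorname{Hom}(I_w,\mathbb F_p)$ has finite index. The characters killing every $I_w$ factor through a fixed open subgroup of the finitely generated group $\mathcal G'/\langle\!\langle\tau_q\rangle\!\rangle$. So the second group is finite. ∎

Homomorphisms and cocycles are determined by their values on the generators. Those considered below that are unramified outside a finite set $\Sigma\supset S$ therefore number $O(1)^{|\Sigma|}$.

### 2.3 Poisson summation

Let $A\subset T$ be an abelian normal subgroup of $G$, and let $\phi':\Gamma\to G/A$. We will also apply this subsection to quotients of $G$. An *adelic lift* of $\phi'$ is a family $\mathbf y=(\mathbf y_v)$ of local lifts to $G$, almost all unramified.

Choose a continuous set-theoretic lift $\tilde\phi$, with obstruction cocycle $o\in Z^2(K,A)$. Write $\mathbf y_v=c_v\tilde\phi$, so that $\mathrm dc_v=-o$. Let $\eta\in Z^1(K,A^*)$. Since $H^3(K,\bar K^\times)=0$, there is a cochain $o'$ with values in $\bar K^\times$ such that $\mathrm do'=\eta\cup o$. Put
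$$\langle\eta,\mathbf y\rangle=\sum_v\operatorname{inv}_v(\eta\cup c_v-o').$$
Almost all terms are unramified and unit-valued, so they vanish. By global reciprocity the sum depends only on $\mathbf y$ and the class of $\eta$, and it vanishes for global $\mathbf y$.

Let $f_v$ be functions on local lifts that are invariant under $A$-conjugation. Assume that for almost all $v$, $f_v$ is the indicator of the unramified lifts. Define
$$\hat f_v(\mathbf y_v)=\frac1{|A|}\sum_{c\in Z^1(K_v,A)}e(\operatorname{inv}_v(\eta\cup c))f_v(c\mathbf y_v),\qquad \Theta(\phi',\eta)=e(\langle\eta,\mathbf y\rangle)\prod_v\hat f_v(\mathbf y_v).$$
The number $\Theta(\phi',\eta)$ is independent of $\mathbf y$. Set it to zero if there is no adelic lift. Then
$$\sum_{\phi\text{ lifting }\phi'}\prod_vf_v(\phi_v)=\frac{|A|}{|H^0(K,A^*)|}\sum_{\eta\in H^1(K,A^*)}\Theta(\phi',\eta).\tag{2}$$

If a global lift exists, take it as $\mathbf y$. Then (2) is the Poisson formula of [AO], written for cocycles. If only adelic lifts exist, then $[o]$ is nonzero and everywhere locally trivial. On everywhere locally trivial $\eta$, the map $\eta\mapsto\langle\eta,\mathbf y\rangle$ is, up to sign, the Poitou–Tate pairing with $[o]$ [Mi, I.4]. That pairing is perfect, so the right side of (2) vanishes.

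### 2.4 Chebotarev in families

We use two known results for Galois extensions of $K$ of bounded degree and absolute discriminant $\Delta$.

The first is the Siegel–Walfisz form of the Chebotarev theorem. If $\Delta$ is at most a fixed power of $\log H$, the error for primes of norm at most $H$ is $O(He^{-c_0\sqrt{\log H}})$. This follows from [LO] and the Siegel–Stark bound for exceptional zeros.

The second is due to Lemke Oliver and Smith [LS, §1.2]. Fix $0<\varrho<1$. Call $K'/K$ *bad* if some faithful irreducible character $\kappa$ of its Galois group satisfies
$$\Big|\sum_{|q|\le H}\kappa(\mathrm{Frob}_q)\Big|\ge \frac{H}{\log H}e^{-c_0\sqrt{\log H}}\quad\text{for some }H\ge(\log\Delta)^{2+[K':K]/(2\varrho)},$$
where $c_0=\min\big(\sqrt\varrho/18,\,1/(29\sqrt{[K':\mathbb Q]})\big)$. Then at most $Q^{\varrho+o(1)}$ bad extensions of bounded degree have $\Delta\le Q$.

**Lemma 4.** *Fix $d_0$. There is a set $\mathcal E$ of squarefree ideals with $\sum_{\mathfrak e\in\mathcal E}|\mathfrak e|^{-1/2}\ll\mathcal L^{-B}$ and the following property. Let $\kappa$ be a bounded class function of mean zero on a Galois group over $K$ of order at most $d_0$. Suppose the extension is unramified outside $S$ and $\mathfrak n$, where $|\mathfrak n|\le X^{d_0}$ and no $\mathfrak e\in\mathcal E$ divides $\mathfrak n$. Then*
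$$\sum_{|q|\le H}\kappa(\sigma_q)\ll H\mathcal L^{-B}\qquad(H\ge Y).$$

*Proof.* Let $\mathfrak r$ be the product of the primes outside $S$ that ramify in an extension. Then $\Delta\ll|\mathfrak r|^{d_0}$. Taking $\varrho=1/(5d_0)$, there are $O(Q^{1/4})$ bad extensions with $|\mathfrak r|\le Q$. Let $\mathcal E$ consist of the ideals $\mathfrak r$ of bad extensions with $|\mathfrak r|>\mathcal L^{4B}$.

Each irreducible constituent of $\kappa$ is faithful on a nontrivial subextension. Either that subextension is not bad, or its discriminant is at most a fixed power of $\log Y$ and Siegel–Walfisz applies. ∎

Take $d_0$ large in terms of $G$, and put
$$\operatorname{err}(\mathfrak s)=\min\Big(1,\ \mathcal L^{-B}+\sum_{\mathfrak e\in\mathcal E}\frac{|(\mathfrak e,\mathfrak s)|}{|\mathfrak e|}\Big).$$
For fixed $0<\vartheta\le1$, summing over squarefree $\mathfrak s$, we have
$$\sum_{|\mathfrak s|\le X}\frac{O(1)^{\#\mathfrak s}}{|\mathfrak s|}\operatorname{err}(\mathfrak s)^\vartheta\ll\mathcal L^{O(1)-\vartheta B}.\tag{3}$$
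Indeed, for $\vartheta=1$ each $\mathfrak e$ contributes at most $\mathcal L^{O(1)}O(1)^{\#\mathfrak e}/|\mathfrak e|$. Hölder's inequality gives the general case.

### 2.5 Cube groups

Let $N\subset T$ be normal in $G$. Put $N_0=G$, $N_1=N$, and for $j\ge1$ put $N_{j+1}=[N,N_j]$ and $\mathfrak g_j=N_j/N_{j+1}$.

For $J\subset[d]$, let $g^J:\{0,1\}^d\to G$ equal $g$ where $\omega_j=1$ for all $j\in J$, and 1 elsewhere. Let $Q_s$ be the group generated by the $g^J$ with $g\in N_{s+|J|}$. These are the Host–Kra cube groups.

The identity $[g^J,h^{J'}]=[g,h]^{J\cup J'}$ gives $[Q_s,Q_t]\subset Q_{s+t}$. Fix an ordering of the sets $J$ by increasing size. Every function $\{0,1\}^d\to G$ is uniquely an ordered product $\prod_J(g_J)^J$. Collecting terms shows that it lies in $Q_s$ exactly when $g_J\in N_{s+|J|}$ for all $J$. In particular:

$$\text{an element of }Q_0\text{ is determined modulo }N_j\text{ by its values at vertices of weight}<j.\tag{4}$$

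## 3. The cancellation estimate

Keep $N$ as in §2.5, and let $\bar\phi:\Gamma\to G/N$ be a surjection lifting $\pi\bmod T$. Put $\varpi=(\bar\phi,\chi)$ and $\Gamma'=\ker\varpi$.

Let $n=d+1$ with $2\le n\le m$. In this section we replace $G$ by $G/N_{n+1}$ or by $G/N_n$, and put $A=N_n$. In the second case $A=1$. Fix the following data.

- A finite set $\Sigma\supset S$ outside which $\bar\phi$ is unramified. The product $\mathfrak s$ of the primes in $\Sigma\setminus S$ has norm at most $X$.
- A cocycle $\eta\in Z^1(K,A^*)$ unramified outside $\Sigma$.
- A formal homomorphism $\phi_\emptyset:F\to G/A$ lifting $\bar\phi$ and killing $\tau_q$ for $q\notin\Sigma$.
- Elements $g_1,\dots,g_n\in N$.
- Disjoint sets $P_1,\dots,P_n$ of primes outside $\Sigma$. Norms in $P_i$ lie in $(H_i,2H_i]$, where $Y\le H_i\le X$. Both $\varpi(\sigma_q)$ and $\eta(\sigma_q)$ are constant for $q\in P_i$.
- Bounded functions $f_v$ on $\operatorname{Hom}(\Gamma_v,G)$ for $v\in\Sigma$, and bounded functions $f_1,\dots,f_n$ of the pair $(\phi(\tau),\phi(\sigma))$. All are invariant under $N$-conjugation.

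For $r\in\prod P_i$, let $\phi_r$ be $\phi_\emptyset$ modified by $\tau_{r_i}\mapsto g_i$ for all $i$. If $\phi_r$ is genuine, put $\Theta(r)=\Theta(\phi_r,\eta)$. Here we use $f_v$ on $\Sigma$, $f_i$ at $r_i$, and the unramified indicator elsewhere. Otherwise put $\Theta(r)=0$.

**Proposition 5.** *Suppose that one of the following holds, for some $G$-conjugates $g_i'$ of the $g_i$.*

*(a) For some $\gamma\in\Gamma'$, we have $\eta(\gamma)([g_1',[\dots,[g_d',g_n]]])\ne0$.*

*(b) $A=1$, and $f_i(g,yh)=e(-\xi_i(y))f_i(g,h)$ for $y\in\mathfrak g_d$, with characters $\xi_i\in\mathfrak g_d^*$. The order of $\xi_n([g_1',[\dots,g_d']])$ is divisible by a prime $p$ with $\mu_p\not\subset L$.*

*Then, uniformly in $X'$,*
$$\sum_{|r_1\cdots r_n|\le X'}\Theta(r)\ll O(1)^{|\Sigma|}H_1\cdots H_n\operatorname{err}(\mathfrak s)^{4^{-n}}.$$

The proof occupies the rest of this section. Write $\sigma_i$ for $\sigma_q$ with $q\in P_i$, and $k_i=\chi(\sigma_i)$. We may assume $\sigma_ig_i=k_ig_i$ in $\mathfrak g_1$, since otherwise no $\phi_r$ is genuine. For $\alpha\in A$ put
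$$\theta_i(\alpha)=k_i^{-1}\eta(\sigma_i)(\sigma_i\alpha).$$
For $\xi\in(\mathfrak g_d^*)^n$, call $\lambda=(\eta,\xi)$ *admissible* if
$$\xi_i(w-\sigma_iw)+\theta_i([w,g_i])=0\qquad(w\in\mathfrak g_d,\ 1\le i\le n).\tag{5}$$
We also use this notion, and the constructions below, with $\eta$ replaced by 0.

### Step 1. An auxiliary group

Use cube groups of dimension $d$. Put $\bar Q=Q_0/Q_1$ and
$$V=Q_1/Q_2=\bigoplus_{J\subset[d]}V_J,\qquad V_J=\mathfrak g_{|J|+1}.$$
Thus $V_\emptyset=\mathfrak g_1$, $V_{[d]\setminus\{i\}}=\mathfrak g_d$ and $V_{[d]}=A$.

The constants $G/N\subset\bar Q$ preserve this decomposition. For $J'\neq\emptyset$, the operator $g^{J'}-1$ sends $w\in V_J$ to $[g,w]\in V_{J\cup J'}$ if $J\cap J'=\emptyset$, and to zero otherwise. Define
$$U=V^*\rtimes\big(\bar Q\times(\mathbb Z/m)^\times\big).$$

For $i\le d$, let $\operatorname{pr}_i:U\to U$ kill the $g^J$ with $i\in J$ and the $V_J^*$ with $i\notin J$, and fix the other generators. On $\bar Q$ this is the substitution $\omega_i=0$. The description of the action shows that the $\operatorname{pr}_i$ are commuting retractions with abelian kernels $U_i$.

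Consequently $U_+=U_1\cdots U_d$ has nilpotency class at most $d$. It centralizes
$$U_*=\bigcap_iU_i=V_\emptyset^*\times\mathfrak g_d,$$
where $y\in\mathfrak g_d$ stands for $y^{[d]}$.

Let $\lambda$ be admissible. The pair $\Psi_\emptyset=(\eta,\varpi)$ is a genuine homomorphism to $U$, with $\eta$ valued in $V_{[d]}^*$. Put $s_i=\Psi_\emptyset(\sigma_i)$ for $i\le n$. Define
$$x_i=(-\xi_i,g_i^{\{i\}})\in U_i\quad(i\le d),\qquad \Lambda(t,y)=t(g_n)-\xi_n(y)\quad((t,y)\in U_*),$$
viewing $\xi_i$ in $V^*_{[d]\setminus\{i\}}$. We claim
$$s_ix_is_i^{-1}=x_i^{k_i},\qquad \Lambda(s_n\zeta s_n^{-1})=\Lambda(\zeta)\quad(\zeta\in U_*).\tag{6}$$
Indeed, let $J\ne\emptyset$ and $t\in V^*_{[d]\setminus J}$. The $V^*$-component of $s_i(t,y^J)s_i^{-1}$ lies in $V^*_{[d]\setminus J}$, and its value at $\sigma_iw$ is $k_i\big(t(w)+\theta_i([y,w])\big)$. Both identities now follow from (5).

Define $\psi:U\to\mathbb C$ by
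$$\psi(u\zeta s_nu^{-1})=e(\Lambda(\zeta))\qquad(u\in U_+,\ \zeta\in U_*),$$
and $\psi=0$ elsewhere.

To see that $\psi$ is well defined, suppose $[u,s_n]\in U_*$. Then $\operatorname{pr}_i(u)$ commutes with $s_n$, so replacing $u$ by $u\operatorname{pr}_i(u)^{-1}$ leaves $[u,s_n]$ unchanged. Doing this for $i=1,\dots,d$ puts $u$ in $U_*$. Then $\Lambda([u,s_n])=0$ by (6).

The function $\psi$ is invariant under $U_+$-conjugation, and
$$\psi(\zeta u)=e(\Lambda(\zeta))\psi(u)\qquad(\zeta\in U_*,\ u\in U).\tag{7}$$

### Step 2. Fixing the lower-order data

Let $W\subset F$ consist of $W_0$, the $\rho_q$ for $q\in\Sigma\setminus S$, and lifts of topological generators of the images of $\Gamma_v$ in $\mathcal G$ for $v\in\Sigma$. We can take $|W|\ll|\Sigma|$.

For $J\subset[n]$, let $\phi_{r,J}$ be $\phi_\emptyset$ modified by $\tau_{r_j}\mapsto g_j$ for $j\in J$. For $J\subset[d]$, let $\Psi^\lambda_{r,J}$ be $\Psi_\emptyset$ modified by $\tau_{r_j}\mapsto x_j$ for $j\in J$. These are formal homomorphisms, because $T$ is the product of its Sylow subgroups.

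The *colour* of $r$ records the values of all these maps, for all admissible $\lambda$:

- at the elements of $W$, when $J\ne[n]$;
- at $\sigma_{r_i}$, when $J\cup\{i\}\ne[n]$.

There are $O(1)^{|\Sigma|}$ colours. Call $\prod_{i=1}^n\beta_i(r)$ a *cylinder function* if $|\beta_i|\le1$ and $\beta_i$ is independent of $r_i$. Each recorded value omits some variable, so the indicator of a colour class is a cylinder function.

It suffices to treat one colour class $\mathcal A$ on which $\Theta$ is not identically zero.

For $w\in F$, the function $J\mapsto\phi_{r,J}(w)$ lies in the $n$-dimensional group $Q_0$ of $G/A$, since this holds on generators. By (4), $\phi_r|_W$ is constant on $\mathcal A$, and $\phi_r(\sigma_{r_i})$ is constant modulo $N_d$. Since $[N_d,N]=A$, the value $\phi_r(\rho_{r_i})$ is constant too. By Lemma 3, every $\phi_r$ with $r\in\mathcal A$ is genuine. These homomorphisms have the same restrictions to $\Gamma_v$ for $v\in\Sigma$.

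Write $\phi_r(\sigma_{r_i})=y_i(r)p_i$, with $p_i\in G$ fixed and $y_i(r)\in\mathfrak g_d$. We use only adelic lifts $\mathbf y$ that have fixed components on $\Sigma$ and are unramified outside $\Sigma\cup\{r_1,\dots,r_n\}$. Write $\mathbf y_{r_i}(\tau_{r_i})=\alpha_ig_i$ with $\alpha_i\in A$. By (1),
$$\hat f_i(\mathbf y_{r_i})=e(-\theta_i(\alpha_i))\,h_i(y_i)$$
for a bounded function $h_i$ on $\mathfrak g_d$, independent of $r$. We set $h_i=0$ where no local lift exists.

Invariance under conjugation by $w\in N_d$ gives
$$h_i(y+w-\sigma_iw)=e(\theta_i([w,g_i]))h_i(y).$$
Hence $\prod_ih_i(y_i)$ is a linear combination of functions $e(-\sum_i\xi_i(y_i))$ with $(\eta,\xi)$ admissible. Put
$$\Phi^\lambda(r)=\langle\eta,\mathbf y\rangle-\sum_i\big(\theta_i(\alpha_i)+\xi_i(y_i)\big).$$
Choosing one $\lambda_0$ that occurs, we get
$$\Theta(r)=\Theta_0\,e(\Phi^{\lambda_0}(r))\,h(y(r)),\qquad|\Theta_0|\le O(1)^{|\Sigma|}.\tag{8}$$
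Here $h$ vanishes when there is no adelic lift. It is a bounded linear combination of the functions $e(\Phi^{(0,\xi)})$ with $(0,\xi)$ admissible. In case (b), $\lambda_0$ is given by the stated characters and $h$ is constant.

### Step 3. Cubes give Galois extensions

A *cube* is a pair $(r^0,r^1)$ with $r_i^0\neq r_i^1$ for all $i$. Its corners are $r^\omega=(r_i^{\omega_i})_i$ for $\omega\in\{0,1\}^n$. Given a cube and an admissible $\lambda$, let $\Psi=\Psi_{r^0,r^1}$ be $\Psi_\emptyset$ modified by
$$\tau_{r_i^1}\mapsto x_i,\qquad\tau_{r_i^0}\mapsto x_i^{-1}\qquad(i\le d).$$
It does not depend on $r_n^0$ or $r_n^1$.

**Lemma 6.** *If all corners lie in $\mathcal A$, then $\Psi$ is genuine. Moreover $\Psi(\sigma_{r_n^\iota})=\zeta^\iota s_n$ with $\zeta^\iota\in U_*$, for $\iota=0,1$.*

*Proof.* Fix the values on all generators except $\tau_{r_j^0}$ and $\tau_{r_j^1}$. Send these two to $(1,1)$, $(x_j,1)$, $(1,x_j)$ or $(x_j^{-1},x_j)$, and call the resulting maps $\Psi_\circ,\Psi_0,\Psi_1,\Psi_*$. They differ by cocycles in the abelian normal subgroup $U_j$, so
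$$\Psi_*(w)=\Psi_1(w)\Psi_0(w)^{-1}\Psi_\circ(w)\qquad(w\in F).$$
Thus $\Psi_0(w)=\Psi_1(w)$ implies $\Psi_*(w)=\Psi_\circ(w)$.

Now let $I\subset[d]$, and suppose that for each $J\subset I$ the value $\Psi_{r^\omega,J}(w)$ is independent of $\omega$. Induction on the number of modified directions shows that making the modifications defining $\Psi$ only for $i\in I$ gives the value $\Psi_\emptyset(w)$ at $w$.

The colour allows three applications of this. Taking $I=[d]$ gives $\Psi=\Psi_\emptyset$ on $W$. Taking $I=[d]\setminus\{i\}$ gives $\Psi(\sigma_{r_i^\iota})\in U_is_i$. The same $I$ gives $\Psi(\sigma_{r_n^\iota})\in U_is_n$ for every $i\le d$, which is the second assertion.

Since $U_i$ is abelian, (6) shows that $\Psi$ kills $\rho_{r_i^\iota}$ for $i\le d$. Lemma 3 now applies. ∎

### Step 4. Reciprocity

Write $\partial$ for the alternating sum $\sum_\omega(-1)^{n-|\omega|}$ over the corners.

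**Lemma 7.** *If all corners lie in $\mathcal A$ and have adelic lifts, then*
$$\partial\Phi^\lambda=\Lambda(\zeta^1)-\Lambda(\zeta^0).$$
*For $\lambda=(0,\xi)$, adelic lifts need not exist. The right side is additive in $\lambda$.*

*Proof.* Write $\phi^\omega=\phi_{r^\omega}$. A superscript $\bullet\iota$ denotes restriction of a family to the face $\omega_n=\iota$, viewed as a function on $\{0,1\}^d$. Every $A$-valued function lies in $Q_1$, and its class in $V$ is its alternating sum in $V_{[d]}$.

Comparing on generators, both $\phi^{\bullet0}$ and $\phi^{\bullet1}$ reduce modulo $Q_1$ to the $\bar Q$-component of $\Psi$. This component makes $V$ a Galois module. The $V^*$-component $\tilde\eta$ of $\Psi$ is a cocycle that restricts to $\eta$ on $A$. It is additive in $\lambda$, which gives the last assertion.

Choose $\tilde\phi^\omega,o^\omega,o'^\omega,c_v^\omega$ as in §2.3. Define the $V$-valued cochains
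$$z=\tilde\phi^{\bullet1}(\tilde\phi^{\bullet0})^{-1},\qquad z_v=\mathbf y_v^{\bullet1}(\mathbf y_v^{\bullet0})^{-1}=z+\partial c_v.$$
Then $\mathrm dz=\partial o$ and each $z_v$ is a cocycle. So $\tilde\eta\cup z+\partial o'$ is a global 2-cocycle. Its invariants sum to zero, which gives
$$\partial\langle\eta,\mathbf y\rangle=\sum_v\operatorname{inv}_v(\tilde\eta\cup z_v).\tag{9}$$

For $v\in\Sigma$ we have $z_v=0$. Outside $\Sigma$ and the primes of the cube, everything is unramified and the term vanishes. It remains to treat $v=r_i^\iota$. Let $\partial_v$ be the part of $\partial$ over the face $\omega_i=\iota$, and write $\pm=(-1)^{1-\iota}$.

Suppose $i\le d$. Then $\tilde\eta(\tau_v)=\mp\xi_i$ and $z_v(\tau_v)=\partial_v\alpha_i\in A$. The $V_{[d]\setminus\{i\}}$-component of an element of $Q_1$ can be read off from either face in direction $i$, as one checks on generators. For $z_v(\sigma_v)$ it is therefore $\pm\partial_vy_i$. Formula (1) applies, and the local term is
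$$\theta_i(\partial_v\alpha_i)+\xi_i(\partial_vy_i).$$

Suppose $i=n$. Then $\tilde\eta(\tau_v)=0$ and $z_v(\tau_v)=\pm g_n+\partial_v\alpha_n\in V_\emptyset\oplus A$. Reading the $\bar Q$-component from $\phi^{\bullet\iota}$ gives $\zeta^\iota=(t,\pm\partial_vy_n)$ for some $t$. By (1) and $\Psi(\sigma_v)=\zeta^\iota s_n$, the local term is
$$\pm t(g_n)+\theta_n(\partial_v\alpha_n)=\pm\Lambda(\zeta^\iota)+\theta_n(\partial_v\alpha_n)+\xi_n(\partial_vy_n).$$

Substituting into (9) proves the formula. For $\lambda=(0,\xi)$, run the same argument with $G/A$ and $V/A$ in place of $G$ and $V$. No lifting is then needed. ∎

### Step 5. An element that forces oscillation

**Lemma 8.** *Let $\Psi$ be genuine. In case (a), let $\lambda=(\eta,\xi)$ be any admissible pair. In case (b), let $\lambda=\lambda_0$. Then there is $\gamma_0\in\mathcal G$, lying in the closed normal closure of $\tau_{r_i^1}$ for each $i\le d$, with $\Psi(\gamma_0)\in U_*$ and $\Lambda(\Psi(\gamma_0))\ne0$.*

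*Proof.* Since $\bar\phi$ is surjective, we can choose a conjugate $\tau_i'$ of $\tau_{r_i^1}$ by an element that carries $g_i$ to $g_i'$ in $\mathfrak g_1$.

In case (a), take $\gamma_0=[\tau_d',[\dots,[\tau_1',\gamma]]]$. We have $\Psi(\gamma)\in U_+\eta(\gamma)$. Since $U_+$ has class at most $d$,
$$\Psi(\gamma_0)=\big((g_d')^{\{d\}}-1\big)\cdots\big((g_1')^{\{1\}}-1\big)\eta(\gamma)\in V_\emptyset^*.$$
Its value at $g_n$ is $(-1)^d\eta(\gamma)([g_1',[\dots,[g_d',g_n]]])\ne0$.

In case (b), some power $\gamma_1$ of $[\tau_1',[\dots,\tau_d']]$ has image $(t,y)\in U_*$ of $p$-power order, with $\xi_n(y)\ne0$. Choose $\delta$ fixing $L$ with $\chi(\delta)\not\equiv1\pmod p$. After raising $\delta$ to a power of $p$, the element $\bar\phi(\delta)\in T/N$ has order prime to $p$. It therefore acts trivially on the $p$-part of each $\mathfrak g_j$, and
$$\Psi(\delta\gamma_1\delta^{-1})=(\chi(\delta)t,y).$$
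If $\Lambda$ vanished on both $(t,y)$ and $(\chi(\delta)t,y)$, then $t(g_n)=0$ and hence $\xi_n(y)=0$. So one of $\gamma_1$ and $\delta\gamma_1\delta^{-1}$ works. ∎

### Step 6. Cauchy–Schwarz

Give each prime of $P_i$ mass $1/H_i$. The total masses are $O(1)$, and coincidences between variables have measure $O(1/Y)$. Put
$$\mathcal S=\Theta_0^{-1}\int 1_{\mathcal A}(r)\,\Theta(r)\,1_{|r_1\cdots r_n|\le X'}.$$

Apply Cauchy–Schwarz in each variable. This bounds $|\mathcal S|^{2^n}$ by a constant times the integral over $(r^0,r^1)$ of the product of the integrand at all corners, conjugated at alternate corners.

Insert (8) and apply Lemma 7 to $\lambda_0$. If some corner has no adelic lift, the factor $h$ at that corner vanishes, so the resulting identity holds on all cubes in $\mathcal A$. Next expand the factor $h(y(r^1))$, and apply Lemma 7 to each resulting $(0,\xi)$.

Fix $r^0$. The factors from corners other than $r^1$ each omit a coordinate of $r^1$, and so does $e(-\Lambda(\zeta^0))$. The indicator $1_{\mathcal A}(r^1)$ is a cylinder function. Hence $|\mathcal S|^{2^n}$ is bounded by $O(1/Y)$ plus boundedly many terms
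$$\int_{r^0}\Big|\int_{r^1}\beta_{r^0}(r^1)\,\psi\big(\Psi_{r^0,r^1}(\sigma_{r_n^1})\big)\,1_{|r_1^1\cdots r_n^1|\le X'}\Big|.\tag{10}$$
Here $\beta_{r^0}$ is a cylinder function and $\lambda$ is as in Lemma 8. By Lemma 6, we may define $\psi\circ\Psi$ to be zero when $\Psi$ is undefined or not genuine.

The function $\psi\circ\Psi$ is invariant under conjugation by $\Gamma''=\ker\Psi_\emptyset$, since $\Psi(\Gamma'')\subset U_+$. Let $\delta$ run over coset representatives of $\Gamma''$, including 1. Enlarge the range of $r_n^1$ to all pairs $(q,\delta)$ with $|q|\in(H_n,2H_n]$, using $\delta\sigma_q\delta^{-1}$ as Frobenius element. Absorb the indicator of the original range into $\beta_{r^0}$.

Now apply Cauchy–Schwarz in $r_1^1,\dots,r_d^1$, introducing second copies $r_1^2,\dots,r_d^2$. This removes the factors of $\beta_{r^0}$ that depend on the last variable. The $2^d$-th power of the inner integral in (10) is then bounded by the integral over the $r_i^1,r_i^2$ of
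$$\frac1{H_n}\Big|\sum_{|q|\in I}\kappa(\sigma_q)\Big|,\qquad\kappa(\gamma)=\sum_\delta\kappa_0(\delta\gamma\delta^{-1}).\tag{11}$$
Here $I\subset(H_n,2H_n]$ is an interval. The function $\kappa_0$ is the product of the $2^d$ functions $\psi\circ\Psi$, alternately conjugated, obtained by choosing $r_i^1$ or $r_i^2$ for each $i\le d$.

Suppose that $r_i^0,r_i^1,r_i^2$ are distinct for each $i$, and that $\kappa_0\ne0$. Take $\gamma_0$ from Lemma 8 for $\Psi_{r^0,r^1}$. Each of the other $2^d-1$ homomorphisms kills some $\tau_{r_i^1}$, and hence kills $\gamma_0$. By (7), translation by $\gamma_0$ multiplies $\kappa_0$ by a root of unity other than 1.

Thus $\kappa$ is a class function of mean zero. It factors through an extension of bounded degree, unramified outside $S$ and
$$\mathfrak n=\mathfrak s\prod_{i\le d}r_i^0r_i^1r_i^2.$$
By Lemma 4, (11) is $O(\mathcal L^{-B})$ unless some $\mathfrak e\in\mathcal E$ divides $\mathfrak n$. In that event, each prime of $\mathfrak e/(\mathfrak e,\mathfrak s)$ is one of the variables. For given $\mathfrak e$ this has measure $O(|(\mathfrak e,\mathfrak s)|/|\mathfrak e|)$.

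Hölder's inequality in $r^0$ gives $|\mathcal S|^{2^{n+d}}\ll\operatorname{err}(\mathfrak s)$. This proves Proposition 5. ∎

## 4. Descent through the lower central series

We return to the original $G$. Every element of $C$ has prime order, since $\operatorname{ind}g^p<\operatorname{ind}g$ when $p$ divides the order of $g$. A *rational class* is the set of $G$-conjugates of the nontrivial powers of an element of $C$.

Call a prime *large* if its norm exceeds $Y$. Let $\mathcal C(\phi)$ be the set of rational classes that contain $\phi(\tau_q)$ for at least $m$ large primes $q$.

### Types

Fix a set $\mathcal C$ of rational classes, and let $N\subset M$ be the subgroup they generate. Let $\bar\phi:\Gamma\to G/N$ be a surjection lifting $\pi\bmod T$. Define the action $*$ on $N$-conjugacy classes in $N$ using $\bar\phi$ in place of $\pi$.

A *type* $\mathbf t$ over $\bar\phi$ consists of nonempty sets $\mathbf t_v$ of lifts of $\bar\phi_v$ to $G$, of the following form.

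- If $v\in S$ or $\bar\phi$ ramifies at $v$, then $\mathbf t_v$ is one $N$-conjugacy class of lifts.
- At any other prime $q$, the set $\mathbf t_q$ consists of all lifts sending $\tau_q$ into a given $N$-class $[g]\subset N$. Almost all of these classes are trivial.

In the second case, $\mathbf t_q$ is nonempty exactly when $\sigma_q*[g]=[g]$, and then $|\mathbf t_q|=|N|$. Put
$$\operatorname{mass}(\mathbf t)=\prod_v\frac{|\mathbf t_v|}{|N|}.$$

The type determines $D(\phi)$ and $\mathcal C(\phi)$. Let $\sum^*$ denote the sum over pairs $(\bar\phi,\mathbf t)$ with $\mathcal C(\mathbf t)=\mathcal C$ and $D(\mathbf t)\le X$. Let $\mathcal N(\mathbf t)$ count the lifts of $\bar\phi$ of type $\mathbf t$.

All these lifts are surjective. Indeed, the image $G'$ satisfies $G'N=G$ and meets each class in $\mathcal C$. So $G'\cap N$ surjects onto $\mathfrak g_1$, and equals $N$ by nilpotence. Therefore
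$$\mathcal N(X)=\sum_{\mathcal C}\sum\nolimits^*\mathcal N(\mathbf t).\tag{12}$$

For $\phi_v:\Gamma_v\to G/N_{j+1}$, let $f_v^j(\phi_v)$ be the number of elements of $\mathbf t_v$ above $\phi_v$, divided by $|N_{j+1}|$. Put
$$\mathcal N_j(\mathbf t)=\sum_{\substack{\phi:\Gamma\to G/N_{j+1}\\ \text{lifting }\bar\phi}}\prod_vf_v^j(\phi_v).$$
Then $\mathcal N_0(\mathbf t)=\operatorname{mass}(\mathbf t)$, and $\mathcal N_j(\mathbf t)=\mathcal N(\mathbf t)$ when $j$ is the nilpotency class of $N$. That class is less than $m$.

For $\eta\in H^1(K,\mathfrak g_1^*)$, let $\operatorname{mass}_\eta(\mathbf t)=\Theta(\bar\phi,\eta)$, formed with the weights $f_v^1$. Suppose $\bar\phi$ and $\eta$ are unramified at $q\notin S$. By (1), replacing the trivial class at $q$ by $[g]$ multiplies $\operatorname{mass}_\eta$ by $e(\eta(\sigma_q)(g))$.

For a union $c\subset N$ of rational classes, put
$$\kappa_{\eta,c}(\gamma)=\sum_{[g]\subset c,\ \gamma*[g]=[g]}e(\eta(\gamma)(g)).$$
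This is the character of the monomial representation $\gamma\cdot[g]=e(\eta(\gamma)(\gamma*g))\,[\gamma*g]$.

Finally, let $\Xi_j=H^1(\Gamma/\Gamma',\mathfrak g_j^*)$ be the group of classes that vanish on $\Gamma'=\ker(\bar\phi,\chi)$. It has bounded order.

**Proposition 9.** *The following hold up to an error $O(X^{1/a}\mathcal L^{-1})$.*

*(i) $\sum^*\mathcal N(\mathbf t)\ll\sum^*\operatorname{mass}(\mathbf t)$.*

*(ii) If (H) holds and $\mathcal C$ consists of all rational classes, then*
$$\sum\nolimits^*\mathcal N(\mathbf t)=\sum\nolimits^*\frac{|M|}{|H^0(K,\mathfrak g_1^*)|}\sum_{\eta\in\Xi_1}\operatorname{mass}_\eta(\mathbf t).$$

*Proof.* For each class in $\mathcal C$, mark an ordered $m$-tuple of distinct large primes with inertia in that class. Replace each type by its markings, with equal weights summing to 1. Both this weight and the condition $\mathcal C(\mathbf t)=\mathcal C$ depend only on the unmarked part of the type.

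Fix $j\geq1$. At a marked prime $q$, the group $\mathfrak g_j$ acts on local homomorphisms to $G/N_{j+1}$ by multiplying $\phi(\sigma_q)$. Let $\mathcal N_j^{\mathrm{av}}$ be $\mathcal N_j$ with each marked weight averaged over this action. The weights are nonnegative, so $\mathcal N_j\ll\mathcal N_j^{\mathrm{av}}$.

Apply (2) to $\mathcal N_j^{\mathrm{av}}$ with $A=\mathfrak g_j$. By local duality, any $\eta$ that contributes is ramified only at $S$ and at unmarked ramified primes of $\mathbf t$. For such $\eta$ the averaging does not change $\Theta$. We claim that the terms with $\eta\notin\Xi_j$ are negligible.

*The case $j\ge2$.* Commutators of length $j$ in elements of the classes in $\mathcal C$ generate $\mathfrak g_j$. So $\eta(\Gamma')$ is nonzero on one such commutator. Choose $n=j$ distinct marked positions belonging to the classes of its entries. Commutators are multilinear and $\eta(\Gamma')$ is $G$-stable. Hence condition (a) holds for any inertia elements $g_i$ in those classes.

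Let only these $n$ primes vary. Let $\Sigma$ consist of $S$ and all other ramified primes of $\mathbf t$. Fix the following:

- $\bar\phi$, a cocycle $\eta$, and the type on $\Sigma$;
- the values on generators of the homomorphism to $G/N_j$;
- the inertia classes and the values $\varpi(\sigma)$, $\eta(\sigma)$ at the varying primes.

For given $\Sigma$ there are $O(1)^{|\Sigma|}$ choices. Split the variables into $O(\mathcal L^n)$ dyadic boxes. Each nonempty box has $H_1\cdots H_n\le X^{1/a}/|\mathfrak s|$. The ranges can be made disjoint by averaging over random partitions of the primes into $n$ parts, which costs a factor $n^n$.

Proposition 5 and (3) bound the total by $X^{1/a}\mathcal L^{O(1)-4^{-n}B}$. This is negligible for large $B$.

*The case $j=1$.* There is $c\in\mathcal C$ such that $\eta(\Gamma')$ is nonzero on one, and hence every, element of $c$. The monomial representation above then has no $\Gamma'$-invariants, so $\kappa_{\eta,c}$ has mean zero. Sum over one marked prime of class $c$ and over its $N$-class. This gives a sum of $\kappa_{\eta,c}(\sigma_q)$ over an interval of large primes, with $O(\mathcal L)$ primes omitted. Lemma 4 and (3) finish the proof of the claim.

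For the boundedly many $\eta\in\Xi_j$ we have
$$|\Theta(\phi',\eta)|\le\Theta(\phi',0)=\prod_vf_v^{j-1}(\phi'_v).$$
So $\sum^*\mathcal N_j\ll\sum^*\mathcal N_{j-1}$ up to a negligible error. Iterating proves (i).

Now assume the hypotheses of (ii), so that $N=M$. Expand each marked weight $f_q^j$ in characters of $\mathfrak g_j$. The term with all characters trivial is $\mathcal N_j^{\mathrm{av}}$.

If $p\nmid|[M,M]|$, the Sylow $p$-subgroup of $M$ is central in $M$, and multiplying $\phi(\sigma_q)$ by it preserves $\mathbf t_q$. So only primes dividing $|[M,M]|$ divide the orders of the characters that occur.

In any other term, take $r_n$ to be a marked prime with nontrivial character, where $n=j+1$. Choose $j$ further marked positions giving a commutator on which this character is nonzero. By (H), condition (b) holds in $G/N_{j+1}$. The same summation as before shows that the term is negligible. Thus $\sum^*\mathcal N_j=\sum^*\mathcal N_j^{\mathrm{av}}$ up to a negligible error.

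Finally, let $j\ge2$ and let $p$ divide $|\mathfrak g_j|$. The image of $\operatorname{Gal}(\bar K/L)$ in $\Gamma/\Gamma'$ is normal and nilpotent. Its prime-to-$p$ part acts on the $p$-part of $\mathfrak g_j^*$ through $\chi$. By (H) it has no nonzero fixed vector there. Inflation–restriction gives
$$H^0(K,\mathfrak g_j^*)=\Xi_j=0.\tag{13}$$
Hence $\sum^*\mathcal N_j=|\mathfrak g_j|\sum^*\mathcal N_{j-1}$ up to a negligible error. Combining this with the step $j=1$ gives (ii). ∎

## 5. Proof of Theorem 1

We use the Halberstam–Richert bound. If $\nu\ge0$ is multiplicative, supported on squarefree ideals and bounded on primes, then
$$\sum_{|\mathfrak n|\le Z}\nu(\mathfrak n)\ll\frac Z{\log2Z}\exp\sum_{|q|\le Z}\frac{\nu(q)}{|q|}.\tag{14}$$

Split the ramified primes of a type outside $S$ into three products:

- $\mathfrak b$, where inertia has index greater than $a$;
- $\mathfrak n$, where inertia lies in $c=\bigcup\mathcal C$;
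- $\mathfrak d$, where inertia lies in $C\setminus c$.

Then $|\mathfrak{dn}|\le X_{\mathfrak b}:=X^{1/a}|\mathfrak b|^{-1-1/a}$. Given $\mathfrak{bd}$, the choices of $\bar\phi$ and of the type at $S$ and $\mathfrak{bd}$ have total mass $\ll O(1)^{\#\mathfrak{bd}}$. The choices at $\mathfrak n$ have total mass $\nu(\mathfrak n)$, where $\nu(q)=\kappa_{0,c}(\sigma_q)$. By trivial bounds, the terms with $|\mathfrak b|>\mathcal L^B$ are negligible.

The mean of $\kappa_{0,c}$ is the number of $\Gamma$-orbits on the $N$-classes in $c$. This equals the number of orbits on the $T$-classes in $c$. To see this, let $g\in c$ have order $p$. The image under $\bar\phi$ of $\operatorname{Gal}(\bar K/L(\mu_p))$ has index dividing $p-1$ in $T/N$, so it contains the Sylow $p$-subgroup. The other Sylow subgroups of $T$ centralize $g$.

The mean is therefore $b$ if $c=C$, and at most $b-1$ otherwise.

### The case $c\ne C$

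By (3), we may discard the terms for which some $\mathfrak e\in\mathcal E$ divides $\mathfrak{bd}$. For the others, use Lemma 4 for large primes and the trivial bound for the remaining primes. Then (14) gives, for $Z\le X$,
$$\sum_{|\mathfrak n|\le Z}\nu(\mathfrak n)\ll\mathcal L^{b-1+O(\varepsilon)}\frac{Z}{\log2Z}.$$

The ideal $\mathfrak d$ has boundedly many large prime factors. Up to a constant, we may therefore give each of them weight $\varepsilon$. Then (14) yields
$$\sum_{|\mathfrak d|\le Z}O(1)^{\#\mathfrak d}\ll\mathcal L^{O(\varepsilon)}\frac{Z}{\log2Z}.$$

Summing dyadically over $\mathfrak d$ and then over $\mathfrak b$, we obtain
$$\sum\nolimits^*\operatorname{mass}(\mathbf t)\ll X^{1/a}\mathcal L^{b-2+O(\varepsilon)}=o(X^{1/a}\mathcal L^{b-1}).$$

### The case $c=C$

Now $N=M$ and $\mathfrak d=1$. Use Siegel–Walfisz for $|q|>\exp(|\mathfrak b|^\varepsilon)$ and the trivial bound below that. This gives
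$$\sum_{|q|\le X}\frac{\nu(q)}{|q|}\le b\log\mathcal L+O(\varepsilon)\log|\mathfrak b|+O_\varepsilon(1).$$
By (14), each $\mathfrak b$ with $|\mathfrak b|\le\mathcal L^B$ contributes
$$\ll X^{1/a}\mathcal L^{b-1}|\mathfrak b|^{-1-1/(2a)}.\tag{15}$$
This is summable over $\mathfrak b$. With (12) and Proposition 9(i), it proves **(A)**.

Assume (H). We evaluate the right side of Proposition 9(ii). By (15), the bound $|\operatorname{mass}_\eta|\le\operatorname{mass}$, and dominated convergence, we may fix $\mathfrak b$, $\bar\phi$, $\eta\in\Xi_1$, and the type at $S$ and $\mathfrak b$.

We may also drop the condition that every rational class occurs at $m$ large primes. By (14), again with weight $\varepsilon$, the added types have mass $\ll X^{1/a}\mathcal L^{b-2+O(\varepsilon)}$.

What remains is a constant times
$$\sum_{|\mathfrak n|\le Z}\ \prod_{q\mid\mathfrak n}\kappa_{\eta,C}(\sigma_q),\tag{16}$$
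where $Z$ is a fixed multiple of $X^{1/a}$ and $\mathfrak n$ is squarefree and prime to a fixed finite set.

The associated Dirichlet series is the Artin $L$-function of $\kappa_{\eta,C}$ times a product that converges absolutely for $\Re s>1/2$. The mean of $\kappa_{\eta,C}$ is an integer, and $|\kappa_{\eta,C}|\le\kappa_{0,C}$. So either that mean is at most $b-1$, or $\kappa_{\eta,C}=\kappa_{0,C}$. By the Selberg–Delange method, (16) equals
$$(c_\eta+o(1))Z(\log Z)^{b-1},\qquad c_\eta\ge0,\quad c_0>0.$$
This proves that $\mathcal N(X)/(X^{1/a}\mathcal L^{b-1})$ has a limit.

It remains to show that the limit is positive. By orthogonality, $\sum_{\eta\in\Xi_1}\operatorname{mass}_\eta(\mathbf t)\ge0$ for every type, so we may restrict to a subfamily. Take $\bar\phi=\pi\bmod M$. Take the types that contain $\pi_v$ at $S$ and at the primes ramified in $\pi$, and have inertia in $C\cup\{1\}$ elsewhere.

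Since $\langle\eta,\pi\rangle=0$, the constant in front of (16) for this subfamily is positive and independent of $\eta$. As $\sum_\eta c_\eta>0$, this proves **(B)**.

Under the hypotheses of (C), there is only one $\bar\phi$, and (13) also holds for $j=1$. Hence
$$\mathcal N(X)\sim|T|\sum_{D(\mathbf t)\le X}\operatorname{mass}(\mathbf t).$$
The series $\sum_{\mathbf t}\operatorname{mass}(\mathbf t)D(\mathbf t)^{-s/a}$ is the Euler product in (C). Delange's Tauberian theorem gives **(C)**. ∎

## 6. Proof of Corollary 2

Take $T=G$, so that $L=K$ and $b=b(K,G)$. The number of $G$-extensions is a constant multiple of the number of surjections. Given Theorem 1, it remains to prove the lower bound, which also supplies a surjection $\pi$. The argument uses only Lemma 3 and Ramsey's theorem.

Choose generators $g_0,\dots,g_s$ of $G$ with $g_0\in C$, and put $\ell=m^m$. Let $P_0,\dots,P_s$ be disjoint ordered sets of $\ell'$ primes outside $S$ with $|q|\equiv1\pmod m$, where $\ell'$ is large in terms of $G$. For $I\subset\bigcup P_j$, let $\phi_I:F\to G$ send $\tau_q$ to $g_j$ for $q\in I\cap P_j$, and kill all other generators.

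Embed $G$ in the units of $\prod_p\mathbb F_p[G_p]$, where the $G_p$ are its Sylow subgroups. The radical $\mathfrak a$ of this ring satisfies $\mathfrak a^m=0$. Möbius inversion gives
$$\phi_I(w)=\sum_{J\subset I}c_J(w),\qquad c_\emptyset(w)=1.$$
Expanding words in the elements $g_j-1$ shows that $c_J(w)\in\mathfrak a^{|J|}$. So $c_J=0$ for $|J|\ge m$.

Colour each $J$ with $|J|\le m$ by the values $c_J(w)$ for $w\in W_0$, together with the ordered list of $c_J(\sigma_q)$ and $c_{J\setminus\{q\}}(\sigma_q)$ for $q\in J$. The product Ramsey theorem gives subsets $I_j\subset P_j$ of size $\ell$ such that the colour of $J\subset I=\bigcup I_j$ depends only on the numbers $|J\cap I_j|$.

Every prime dividing $m$ divides $\binom\ell i$ for $1\le i\le m$. Grouping equal terms therefore gives
$$\phi_I(w)=1\quad(w\in W_0),\qquad\phi_I(\sigma_q)=\phi_{I_j}(\sigma_q)\in\langle g_j\rangle\quad(q\in I_j).$$
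So $\phi_I$ kills every $\rho_q$, and it is genuine by Lemma 3. It is surjective by construction.

Now fix $P_1,\dots,P_s$. Then $D(\phi_I)\ll\prod_{q\in I_0}|q|^a$. Let $P_0$ vary among the eligible primes of norm at most a small constant times $X^{1/(a\ell)}$.

Every $\ell'$-set of these primes contains a suitable $\ell$-set $I_0$. By double counting, a positive proportion of all $\ell$-sets are suitable. Distinct sets give distinct surjections, so
$$\mathcal N(X)\gg X^{1/a}(\log X)^{-\ell}.\qquad∎$$
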